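\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\lp}{lp}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Inf}{Inf}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\epsilon}

\title{Robust Satisfiability of CSPs by Linear Programming\\
and under Variable Deletion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
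\maketitle

\begin{abstract}
Barto and Kozik determined which constraint satisfaction problems (CSPs) can be
solved robustly by semidefinite programming. We settle the corresponding
questions for linear programming and for errors that affect variables rather
than constraints. For every finite constraint language we show the following.
\begin{itemize}
\item The basic LP solves the CSP robustly if and only if the language has
symmetric polymorphisms of all arities. The loss is then $O(1/\log(1/\eps))$,
which is optimal in general. This bound was previously known for languages of
width one, a strictly smaller class.
\item Suppose an instance becomes satisfiable when an $\eps$ fraction of its
variables is deleted. For the same languages, one can efficiently make it
satisfiable by deleting an $O(\log\log(1/\eps)/\log(1/\eps))$ fraction. For all
other languages, no vanishing fraction can be achieved, assuming
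$\mathrm{P}\ne\mathrm{NP}$ and the Unique Games conjecture, of which a proof was
recently announced.
\item The dividing condition is decidable: a symmetric polymorphism of one
explicit arity implies symmetric polymorphisms of all arities.
\end{itemize}
Like the scheme that Brakensiek, Ciardo, Guruswami, Potechin and
\v{Z}ivn\'y use for equality constraints, our rounding scheme
tolerates a separate perturbation at each variable. We obtain it by passing to a
cover of the instance with a bounded number of sheets.
\end{abstract}

\section{Introduction}

Every CSP over a finite domain is either solvable in polynomial time or
NP-complete~\cite{Bul17,Zhu20}. Some of the tractable ones stay tractable when
the input is slightly corrupted. Following Zwick~\cite{Zwi98}, an algorithm is
\emph{robust} with \emph{loss} $g$ if it violates at most a $g(\eps)$ fraction of
the constraints whenever some assignment violates at most an $\eps$ fraction,
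where $g(\eps)\to0$ as $\eps\to0$. Barto and Kozik~\cite{BK16} proved the
conjecture of Guruswami and Zhou~\cite{GZ12} that robust algorithms exist exactly
for the CSPs of bounded width, unless $\mathrm{P}=\mathrm{NP}$. Their algorithm
rounds a semidefinite program (SDP).

The case of linear programming was studied first, but was left unfinished. Kun,
O'Donnell, Tamaki, Yoshida and Zhou~\cite{KOTYZ12}, and independently Dalmau and
Krokhin~\cite{DK13}, showed that the basic LP robustly solves every CSP of
\emph{width one}, a class that contains Horn-SAT. Kun et al.\ also showed that
the basic LP decides exact satisfiability if and only if the language has
symmetric polymorphisms of all arities. They claimed that these two classes
coincide, which would have completed the picture. The claim is false, as the
language
\[
\{(a,b,c): a+b+c\ge1\},\qquad \{(a,b,c): a+b+c\le-1\}
\]
over $\{-1,0,1\}$ shows~\cite{KS16}. Dalmau, Krokhin and Manokaran~\cite{DKM18}
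gave a sufficient condition for the LP to achieve linear loss. To our knowledge,
the general question has remained open.

\begin{question}\label{q:lp}
Which CSPs does the basic LP solve robustly? Does it robustly solve every CSP
that it decides?
\end{question}

The answer matters beyond this one relaxation. The integrality gap of the basic
LP also governs approximation by constant-query algorithms on instances of
bounded degree~\cite{Yos11}, by constant levels of the Sherali--Adams
hierarchy~\cite{GT18}, and by multi-pass streaming algorithms~\cite{FMW25}.

A second question arises when the errors lie in the variables. We are given an
instance that becomes satisfiable once an $\eps$ fraction of its variables is
deleted, together with all constraints on them. We must delete a $g(\eps)$
fraction and satisfy \emph{every} remaining constraint. If this can be done
efficiently with $g(\eps)\to0$, we call the CSP \emph{deletion-robust}. Bounded
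width is no longer enough. Bansal and Khot~\cite{BaK09} showed under the Unique
Games conjecture (UGC)~\cite{Kho02} that $2$-coloring is not deletion-robust, and
the guarantees of Ghoshal and Louis~\cite{GL21} for such problems deteriorate as
the instance grows. A related obstacle, for constraints of unbounded arity, was
recently studied in~\cite{BEM26}.

\begin{question}\label{q:del}
Which CSPs are deletion-robust?
\end{question}

\subsection{Our Results}

We answer both questions for all finite languages over finite domains. The two
answers are the same.

\paragraph{Robustness of the basic LP.}
Whenever the basic LP decides a CSP, it also tolerates noise.

\begin{theorem}[LP robustness, informal]\label{thm:lp-informal}
The basic LP robustly solves $\CSP(\Gamma)$ if and only if $\Gamma$ has symmetric
polymorphisms of all arities. In that case it can be rounded in deterministic
polynomial time with loss $O(1/\log(1/\eps))$.
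\end{theorem}

This uses no complexity assumption. The loss matches the LP integrality gap for
Horn-3-SAT~\cite{GZ12}.

\paragraph{A dichotomy for variable deletion.}
The next result is the analogue of the Barto--Kozik theorem for deleted
variables.

\begin{theorem}[Deletion dichotomy, informal]\label{thm:del-informal}
If $\Gamma$ has symmetric polymorphisms of all arities, then $\CSP(\Gamma)$ is
deletion-robust with loss $O(\log\log(1/\eps)/\log(1/\eps))$. Otherwise, assuming
the UGC, it is not deletion-robust unless $\mathrm{P}=\mathrm{NP}$.
\end{theorem}

A proof of the UGC has been announced in~\cite{Ope26}. With that result, the
dichotomy rests only on $\mathrm{P}\ne\mathrm{NP}$. As a general bound, the loss
is optimal up to the factor $\log\log(1/\eps)$ (Remark~\ref{rem:lower}). We do
not know whether that factor is needed.

\paragraph{One arity suffices.}
The condition above involves infinitely many polymorphisms. Whether it can be
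decided is a question considered in~\cite{CK16,CL17}. Brady and Mui~\cite{BM21}
treated domains of size at most four, and Larrauri~\cite{Lar25} showed that the
analogous problem for promise CSPs is undecidable. Our proof gives a finite test.

\begin{theorem}[Finite criterion]\label{thm:arity-informal}
Let $\Gamma$ have domain size $s$ and relations of arity at most $k$. If $\Gamma$
has a symmetric polymorphism of arity $(k2^s)!$, then it has symmetric
polymorphisms of all arities.
\end{theorem}

We also extend the half-integrality of the LP for 2-SAT to every language of
bounded width: an LP solution of cost zero can be replaced by one with bounded
denominators (Corollary~\ref{cor:denominators}).

\subsection{Technical Overview}

\paragraph{Spacious rounding.}
A notion similar to ours appears in the proof by Brakensiek, Ciardo, Guruswami, Potechin and
\v{Z}ivn\'y~\cite[Section~6]{BCGPZ26} that equality constraints preserve
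robustness. They view a rounding scheme as a map applied to the fractional value
of each variable, with randomness shared by all variables. They make the scheme
\emph{spacious}, meaning that it still works when every fractional value is moved
slightly and separately. Then they correlate the rounding so that nearby values
receive the same output.

Variable deletion is a perturbation of this kind. If the LP deletes a variable to
the extent $\delta$, then the distribution of that variable may be off by about
$\delta$ in all its constraints at once. We therefore ask for a spacious scheme
that may refuse to round a value, with small probability, but never errs on the
values that it accepts. The scheme in~\cite{BCGPZ26} comes from smoothing an
algorithm that is assumed to be robust. Here no such algorithm is given, and the
exact rounding supplied by symmetric polymorphisms has no evident continuity. The
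next two steps construct our scheme.

\paragraph{Levels.}
We discard all values whose LP mass is below a shared random threshold. We then
round the mass of every set $S$ of remaining values to a shared, randomly shifted
grid, and call the result the \emph{level} of $S$. Away from the grid points,
propagating $S$ through a constraint cannot lower its level, even after a
perturbation. Thus errors do not accumulate along long walks. Thresholds at a
random scale go back to~\cite{Zwi98,KOTYZ12,DK13}, and Barto and
Kozik~\cite{BK16} use a shifted grid for the lengths of SDP vectors.

\paragraph{Covers.}
Levels alone do not give a solution. A closed walk may carry a set to a different
set of the same level, as an odd cycle does in $2$-coloring. SDP algorithms
remove such walks by random cuts~\cite{BK16,DKKMMO19}, which an LP solution does
not support. We keep these walks and unwind them. Each constraint matches up sets
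of equal level by partial bijections. We extend these to permutations of a fixed
finite set, and use the permutations to define a cover of the instance. No closed
walk of the cover has the bad behavior, so a theorem of Kozik~\cite{Koz21} shows
that the cover is satisfiable. One symmetric polymorphism then merges the sheets
of the cover into a solution of the original instance.

Building a finite cover by completing partial bijections is a classical device;
see Stallings~\cite{Sta83}. The bipartite double cover plays a similar role in
the half-integrality of vertex cover~\cite{NT75}. For other connections between
the basic LP and local symmetries of instances, see Butti and Dalmau~\cite{BD21}.

\paragraph{Hardness.}
This part follows known methods. We compose an LP gap instance with a unique
game, using long codes with a rare symbol that stands for deletion, in the manner
of Bansal and Khot~\cite{BaK09} and of Kumar, Manokaran, Tulsiani and
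Vishnoi~\cite{KMTV11}.

\subsection{Paper Outline}

Section~\ref{sec:prelim} fixes notation and states the results that we quote.
Section~\ref{sec:cover} contains the covering argument. Section~\ref{sec:lp}
proves Theorems~\ref{thm:lp-informal} and~\ref{thm:arity-informal}.
Sections~\ref{sec:spacious} and~\ref{sec:hard} prove the two halves of
Theorem~\ref{thm:del-informal}. Section~\ref{sec:concl} lists open questions.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{CSPs}

A \emph{language} $\Gamma$ is a finite set of nonempty relations on a finite set
$D$, with arities between $1$ and $k$. Throughout,
\[
s=|D|,\qquad K=k2^s,\qquad N=K!,
\]
and constants hidden by $O(\cdot)$ depend only on $\Gamma$. An \emph{instance}
$\cI$ of $\CSP(\Gamma)$ has a finite set $V$ of variables and a finite list of
constraints $C=((x_1,\dots,x_r),R)$ with $R\in\Gamma$. A variable may occur more
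than once in a constraint. A \emph{solution} is a map $f:V\to D$ with
$(f(x_1),\dots,f(x_r))\in R$ for every constraint. Depending on the problem,
either the constraints or the variables carry positive rational weights that sum
to one.

Let $\bot$ be a new symbol. Let $R^\bot\subseteq(D\cup\{\bot\})^r$ consist of $R$
and all tuples that contain $\bot$. A \emph{partial solution} is a map
$f:V\to D\cup\{\bot\}$ with $(f(x_1),\dots,f(x_r))\in R^\bot$ for every
constraint. Its \emph{cost} is the weight of $f^{-1}(\bot)$. We say that
$\CSP(\Gamma)$ is \emph{deletion-robust with loss $g$}, where $g(\eps)\to0$ as
$\eps\to0$, if a polynomial-time algorithm finds a partial solution of cost at
most $g(\eps)$ whenever one of cost at most $\eps$ exists.

\subsection{Basic LP}

Let $\Delta_D$ be the set of probability distributions on $D$. A solution of the
\emph{basic LP} consists of a point $p_x\in\Delta_D$ for each variable $x$, and,
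for each constraint $C=((x_1,\dots,x_r),R)$, a distribution $\mu_C$ on $D^r$
whose $i$-th marginal is $p_{x_i}$. Put $\eps_C=1-\mu_C(R)$. The cost of the LP
solution is the weighted average of the $\eps_C$, and $\lp(\cI)$ is the minimum
cost. The LP \emph{robustly solves} $\CSP(\Gamma)$ if, for some $g$ with
$g(\eps)\to0$, every instance with $\lp(\cI)\le\eps$ has an assignment that
violates weight at most $g(\eps)$. In that case, every instance with $\lp(\cI)=0$
has a solution.

\subsection{Polymorphisms}\label{sec:pol}

A map $f:D^n\to D$ is a \emph{polymorphism} of $\Gamma$ if, for every
$R\in\Gamma$ and every matrix with $n$ rows, all in $R$, applying $f$ to the
columns gives a tuple of $R$. It is \emph{symmetric} if it depends only on the
multiset of its arguments, and \emph{idempotent} if $f(a,\dots,a)=a$ for all $a$.

Let $\cI_n$ be the following instance. Its variables are the multisets of $n$
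elements of $D$. For every $R\in\Gamma$ and every matrix with $n$ rows in $R$, it
imposes $R$ on the multisets formed by the columns.

\begin{lemma}[\cite{KOTYZ12}]\label{lem:In}
The solutions of $\cI_n$ are the symmetric polymorphisms of arity $n$, and
$\lp(\cI_n)=0$.
\end{lemma}
\begin{proof}
The first part restates the definition. For the second, let $p_x$ be the
distribution of a random member of the multiset $x$, and let $\mu_C$ be the
distribution of a random row of the matrix.
\end{proof}

A language is a \emph{core} if all its unary polymorphisms are bijections. We
recall why our algorithmic statements need only be proved for cores. Take a unary
polymorphism $h$ with smallest image $D'$, and replace it by a power that fixes
$D'$ pointwise. The relations $h(R)=R\cap(D')^r$ form a core $\Gamma'$. Applying
$h$ turns solutions, partial solutions and LP solutions over $\Gamma$ into ones
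over $\Gamma'$, without raising the cost or any $\eps_C$. Those over $\Gamma'$
are already valid over $\Gamma$. A symmetric polymorphism $f$ of $\Gamma$ gives
one of $\Gamma'$, namely $h\circ f$ restricted to $D'$. Finally, the number $N$
for $\Gamma'$ divides the one for $\Gamma$, and repeating arguments turns a
symmetric polymorphism into one of any arity that divides its own.

In a core, a symmetric polymorphism $f$ can be made idempotent by composing it
with the inverse of the automorphism $a\mapsto f(a,\dots,a)$.

\subsection{Bounded Width}

A language has \emph{bounded width} if its CSP is decided by local consistency
checking. A language has bounded width if and only if its core does. We use the
notion only through Theorems~\ref{thm:bw} and~\ref{thm:kozik}.

\begin{theorem}[{\cite{BK14}; see \cite[Section~3]{BK16}}]\label{thm:bw}
Let $\Gamma$ be a core. If $\Gamma$ has bounded width, then a solution of any
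satisfiable instance can be found in polynomial time. Otherwise there are a set
$U\subseteq D$, a nontrivial abelian group $G$ and a surjection $U\to G$ such
that every idempotent polymorphism, of any arity $n$, preserves $U$ and induces a
group homomorphism $G^n\to G$.
\end{theorem}

\begin{corollary}\label{cor:bw}
A core with a symmetric polymorphism of arity $N$ has bounded width.
\end{corollary}
\begin{proof}
Otherwise we get an idempotent symmetric homomorphism $\varphi:G^N\to G$ with
$1<|G|\le s$. Since $|G|$ divides $N$, every $a\in G$ satisfies
$a=\varphi(a,\dots,a)=N\varphi(a,0,\dots,0)=0$, a contradiction.
\end{proof}

A \emph{list instance} is an instance of $\CSP(\Gamma)$ with two additional
pieces of data. Each variable $x$ has a nonempty list $D_x\subseteq D$. Each
constraint $C=((x_1,\dots,x_r),R)$ has a subset $R_C\subseteq R$ whose projection
to position $i$ is exactly $D_{x_i}$, for every $i$. A \emph{step} from $x_i$ to
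$x_j$ is a triple $(C,i,j)$. It acts on sets $S\subseteq D_{x_i}$ by
\[
S+(C,i,j)=\{a_j:(a_1,\dots,a_r)\in R_C,\ a_i\in S\}.
\]
A \emph{walk} $P$ is a sequence of steps, each starting at the variable where the
previous one ends. The set $S+P$ is obtained by applying the steps in order. We
write $P+Q$ for concatenation, and $nP$ for $n$ repetitions of a closed walk $P$.

A list instance is \emph{$jpq$-consistent} if, for every variable $x$ and all
closed walks $P,Q$ at $x$, there is $j\ge0$ such that
\begin{equation}\label{eq:jpq}
a\in\{a\}+j(P+Q)+P\qquad\text{for all }a\in D_x.
\end{equation}

\begin{theorem}[Kozik~\cite{Koz21}; see also~\cite{Bra22}]\label{thm:kozik}
Let $\Gamma$ be a core of bounded width. Suppose that a list instance is
$jpq$-consistent, and that all its sets $D_x$ and $R_C$ are closed under the
idempotent polymorphisms of $\Gamma$. Then it has a solution.\footnote{Repeated
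variables make no difference. An occurrence can be replaced by a fresh copy tied
to the original by an equality constraint, and this creates no new relations
along closed walks.}
\end{theorem}

The closure assumption can be dropped if the solution need not respect the lists.

\begin{corollary}\label{cor:kozik}
Let $\Gamma$ be a core of bounded width. The instance of $\CSP(\Gamma)$
underlying a $jpq$-consistent list instance has a solution.
\end{corollary}
\begin{proof}
Replace every $D_x$ and $R_C$ by its closure under the idempotent polymorphisms.
Closure commutes with projections, and the closure of $R_C$ lies in $R$. So the
result is a list instance. For a closed walk $W$ at $x$ in the new instance, the
set of $a$ with $a\in\{a\}+W$ is closed under the idempotent polymorphisms. For
the walk in~\eqref{eq:jpq} this set contains the old list, and hence the new one.
Theorem~\ref{thm:kozik} now applies.
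\end{proof}

\subsection{Unique Games and Influences}

A \emph{unique game} with label set $[L]$ is a probability distribution on
finitely many edges $(u,v,\pi)$. Here $u$ is a left vertex, $v$ is a right
vertex, and $\pi$ is a permutation of $[L]$. A labeling $\Lambda$ satisfies the
edge if $\Lambda(u)=\pi(\Lambda(v))$. The \emph{value} is the largest probability
with which a labeling satisfies a random edge. The UGC states that for every
$\zeta>0$ there is an $L$ for which it is NP-hard to distinguish value at least
$1-\zeta$ from value at most $\zeta$.

Let $\Omega$ be a finite set with the uniform measure. For $F:\Omega^L\to[0,1]$,
let $\Inf^{\le d}_l(F)$ be the sum of the squared Fourier coefficients of degree
at most $d$ that involve coordinate $l$. This quantity is at most $1$, is convex
in $F$, and satisfies $\sum_l\Inf^{\le d}_l(F)\le d$.

\begin{theorem}[{Dinur--Mossel--Regev~\cite[Theorem~3.1]{DMR09}}]\label{thm:dmr}
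Let $T$ be a symmetric, irreducible and aperiodic Markov operator on $\Omega$,
and let $0<\kappa<1$. There are $\tau>0$ and $d\in\mathbb N$ such that the
following holds for all $L$. If $F,H:\Omega^L\to[0,1]$ have means at least
$\kappa$ and $\langle F,T^{\otimes L}H\rangle=0$, then
$\Inf^{\le d}_l(F)\ge\tau$ for some $l$.
\end{theorem}

To obtain this form, scale both functions to have mean $\kappa$ and note that the
Gaussian lower bound in~\cite{DMR09} is positive.

\section{Solving Graded Instances by Covers}\label{sec:cover}

In this section we isolate a consistency condition that survives perturbations of
an LP solution, and show that it suffices for satisfiability.

\begin{definition}[Graded instance]\label{def:graded}
Suppose that each variable $x$ of a list instance has a \emph{level function}
$\ell_x:2^{D_x}\to\Z$. For a constraint $C$ on $(x_1,\dots,x_r)$, let $H_C$ be
the undirected graph on the pairs $(i,S)$ with $i\in[r]$ and
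$S\subseteq D_{x_i}$, in which $(i,S)$ is joined to $(j,T)$ whenever
\[
T=S+(C,i,j)\quad\text{and}\quad\ell_{x_j}(T)=\ell_{x_i}(S).
\]
The instance is \emph{graded} if the following conditions hold.
\begin{enumerate}
\item[(G1)] If $S\subsetneq S'\subseteq D_x$, then $\ell_x(S)<\ell_x(S')$.
\item[(G2)] For every step $(C,i,j)$ and every $S\subseteq D_{x_i}$, we have
$\ell_{x_j}(S+(C,i,j))\ge\ell_{x_i}(S)$.
\item[(G3)] No component of any $H_C$ contains two vertices $(i,S)$ and $(i,S')$
with $S\ne S'$.
\end{enumerate}
\end{definition}

Each condition concerns a single variable or a single constraint. The main result
of this section draws a global conclusion from them.

\begin{theorem}\label{thm:cover}
Let $\Gamma$ be a core of bounded width and let $\cI$ be graded. Then one can
assign to each variable $x$ a multiset $M_x$ of $N$ elements of $D$ with the
following property. For every constraint $((x_1,\dots,x_r),R)$, there is an
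$N\times r$ matrix with rows in $R$ whose $i$-th column is an ordering of
$M_{x_i}$, for every $i$.
\end{theorem}

\begin{corollary}\label{cor:graded}
If a core $\Gamma$ has a symmetric polymorphism $f$ of arity $N$, then every
graded instance has a solution.
\end{corollary}
\begin{proof}
By Corollary~\ref{cor:bw}, Theorem~\ref{thm:cover} applies. The map
$x\mapsto f(M_x)$ is a solution.
\end{proof}

\subsection{Tagged Instances}

A \emph{tagging} of a graded instance is a family of injective maps
$\lambda_x:2^{D_x}\to[K]$ such that $\lambda_{x_i}(S)=\lambda_{x_j}(T)$ whenever
$(i,S)$ and $(j,T)$ are adjacent in some $H_C$. In words, a step that preserves
the level of a set also preserves its tag.

\begin{lemma}\label{lem:tagged}
A graded instance that has a tagging is $jpq$-consistent.
\end{lemma}
\begin{proof}
Let $P,Q$ be closed walks at $x$, and let $W=P+Q$. For $a\in D_x$, consider
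\[
S=\bigcup_{n\ge0}\bigl(\{a\}+nW\bigr),\qquad\text{so that}\qquad
S+W=\bigcup_{n\ge1}\bigl(\{a\}+nW\bigr)\subseteq S.
\]
By (G2), the level of $S+W$ is at least that of $S$. By (G1), the inclusion is
therefore an equality. Hence $a\in\{a\}+n_aW$ for some $n_a\ge1$.

The maps $S\mapsto S+nW$ on $2^{D_x}$, for $n\ge1$, form a finite semigroup. So
one of them, say for $n=n_0$, is idempotent. Let $j$ be a positive common
multiple of $n_0$ and all the $n_a$. For $a\in D_x$ put $S_a=\{a\}+jW$. Then
\[
a\in S_a\qquad\text{and}\qquad S_a+jW=S_a.
\]
Follow the set $S_a$ along the walk $jW$. Its level never decreases and returns
to its initial value. So every step preserves the level, and hence the tag. The
walk $P$ is an initial segment of $jW$ that ends at $x$. Thus
$\lambda_x(S_a+P)=\lambda_x(S_a)$, and injectivity gives $S_a+P=S_a$. In
particular $a\in S_a+P$, which is~\eqref{eq:jpq}.
\end{proof}

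\subsection{Proof of Theorem~\ref{thm:cover}}

Identify $2^D$ with a subset of $[K]$. Let $G$ be the symmetric group on $[K]$,
so $|G|=N$.

Fix a constraint $C$ on $(x_1,\dots,x_r)$. The graph $H_C$ has at most $k2^s=K$
vertices, so we can number its components by distinct elements of $[K]$. For each
position $i$, consider the map that sends $S\subseteq D_{x_i}$ to the number of
the component of $(i,S)$. It is injective by (G3). Extend it to a permutation
$\sigma_{C,i}\in G$. By construction,
\begin{equation}\label{eq:sigma}
\sigma_{C,i}(S)=\sigma_{C,j}(T)
\quad\text{whenever $(i,S)$ and $(j,T)$ are adjacent in $H_C$.}
\end{equation}

We now define the cover $\widetilde\cI$. Its variables are the pairs $(x,g)$ with
$g\in G$, and $(x,g)$ has the same list and level function as $x$. For each
constraint $C=((x_1,\dots,x_r),R)$ and each $g\in G$, it has the constraint
\[
\Bigl(\bigl((x_1,g\circ\sigma_{C,1}),\dots,(x_r,g\circ\sigma_{C,r})\bigr),
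\,R\Bigr),
\]
with the same subset $R_C$. Every variable and constraint of $\widetilde\cI$ is a
copy of one of $\cI$, so $\widetilde\cI$ is graded.

Put $\lambda_{(x,g)}(S)=g(S)$. These maps are injective. They form a tagging of
$\widetilde\cI$, as one sees by applying $g$ to both sides of~\eqref{eq:sigma}.
By Lemma~\ref{lem:tagged} and Corollary~\ref{cor:kozik}, the cover has a solution
$\widetilde f$.

Let $M_x$ be the multiset of the values $\widetilde f(x,g)$ for $g\in G$. For a
constraint $C$, take the matrix whose entry in row $g$ and column $i$ is
$\widetilde f(x_i,g\circ\sigma_{C,i})$. Its rows lie in $R$ because
$\widetilde f$ is a solution. Its $i$-th column is an ordering of $M_{x_i}$
because $g\mapsto g\circ\sigma_{C,i}$ permutes $G$. \qed

\section{Robust Rounding of the Basic LP}\label{sec:lp}

In this section we prove the following theorem, which contains
Theorems~\ref{thm:lp-informal} and~\ref{thm:arity-informal}.

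\begin{theorem}\label{thm:lp}
For every language $\Gamma$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\Gamma$ has symmetric polymorphisms of all arities.
\item[(b)] $\Gamma$ has a symmetric polymorphism of arity $N$.
\item[(c)] A deterministic polynomial-time algorithm, given an instance with
$\lp(\cI)\le\eps$ for some $\eps\in(0,1/2]$, finds an assignment that violates
weight $O(1/\log(1/\eps))$. It need not be told $\eps$.
\item[(d)] The basic LP robustly solves $\CSP(\Gamma)$.
\end{enumerate}
\end{theorem}

\subsection{From LP Solutions to Graded Instances}\label{sec:levels}

Fix a \emph{threshold} $t\in(0,1/s]$ and a \emph{shift} $\theta\in[0,1)$. For a
real number $z$ and for $p\in\Delta_D$, define
\[
w=\frac{t}{3k},\qquad
\ell(z)=\Bigl\lfloor\frac zw+\theta\Bigr\rfloor,\qquad
e(p)=\sum_{a:\,p(a)<t}p(a).
\]
Given an LP solution, set
\[
D_x=\{a:p_x(a)\ge t\},\qquad \ell_x(S)=\ell(p_x(S)).
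\]
The lists are nonempty because $t\le1/s$. For a constraint
$C=((x_1,\dots,x_r),R)$, set
\[
R_C=R\cap(D_{x_1}\times\dots\times D_{x_r}),\qquad
e_C=\eps_C+\sum_{i=1}^r e(p_{x_i}).
\]
By the union bound,
\begin{equation}\label{eq:outside}
\mu_C(D^r\setminus R_C)\le e_C.
\end{equation}
We call $C$ \emph{good} if
\begin{equation}\label{eq:good}
\ell\bigl(p_{x_j}(T)+e_C\bigr)=\ell\bigl(p_{x_j}(T)\bigr)
\qquad\text{for all }j\in[r]\text{ and }T\subseteq D.
\end{equation}

\begin{lemma}\label{lem:good}
The good constraints form a graded instance.
\end{lemma}
\begin{proof}
Each element of $D_x$ has mass at least $t\ge w$, which gives (G1).

Let $C$ be good. Since $\ell(z+w)=\ell(z)+1$, condition~\eqref{eq:good} forces
$e_C<w$. Every $a\in D_{x_i}$ has mass at least $t>e_C$, so by~\eqref{eq:outside}
it occurs in position $i$ of some tuple of $R_C$. Thus we have a list instance.

For $S\subseteq D_{x_i}$, let $E_{i,S}$ be the set of tuples in $D^r$ whose
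$i$-th entry lies in $S$. Then $\mu_C(E_{i,S})=p_{x_i}(S)$. If $T=S+(C,i,j)$,
then $E_{i,S}\cap R_C\subseteq E_{j,T}$, and therefore
\begin{equation}\label{eq:leak}
\mu_C(E_{i,S}\setminus E_{j,T})\le e_C.
\end{equation}
In particular $p_{x_i}(S)\le p_{x_j}(T)+e_C$. Together with~\eqref{eq:good}, this
gives (G2).

Suppose in addition that $S$ and $T$ have the same level. Then their masses
differ by less than $w$, and~\eqref{eq:leak} yields
\begin{equation}\label{eq:symdiff}
\mu_C(E_{i,S}\triangle E_{j,T})
=2\mu_C(E_{i,S}\setminus E_{j,T})+p_{x_j}(T)-p_{x_i}(S)<3w.
\end{equation}
Assume that (G3) fails for $C$. Among all paths of $H_C$ that join two distinct
vertices with the same position, take a shortest one. Let its ends be $(i,S)$ and
$(i,S')$. By minimality, the vertices before the last one have distinct
positions. So the path has at most $k$ edges. Summing~\eqref{eq:symdiff} along it
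gives
\[
p_{x_i}(S\triangle S')=\mu_C(E_{i,S}\triangle E_{i,S'})<3kw=t.
\]
But $S\triangle S'$ is a nonempty subset of $D_{x_i}$, so its mass is at least
$t$. This contradiction proves (G3).
\end{proof}

If the LP solution has cost zero, choose $t$ no larger than any positive number
$p_x(a)$. Then every $e_C$ is zero and every constraint is good. Combining this
with Theorem~\ref{thm:cover} gives the following, which does not need symmetric
polymorphisms.

\begin{corollary}\label{cor:denominators}
If $\Gamma$ has bounded width and $\lp(\cI)=0$, then the basic LP has a solution
of cost zero in which all probabilities are multiples of $1/N$.
\end{corollary}
\begin{proof}
Pass to the core. Take a random member of $M_x$ for $p_x$, and a random row of
the matrix in Theorem~\ref{thm:cover} for $\mu_C$.
\end{proof}

\subsection{Shared Randomness}

For $0<\delta\le1/2$, let $m=\lceil\frac12\log_2(1/\delta)\rceil$. Let
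$\Xi_\delta$ be the distribution of $(t,\theta)$, where $t$ is uniform in
$\{2^{-n}/s:0\le n<m\}$ and $\theta$ is independent and uniform in $[0,1)$. Every
threshold in its support satisfies
\begin{equation}\label{eq:tmin}
t\ge\sqrt\delta/s.
\end{equation}
For fixed $t$, every real $z$ and every $b\ge0$, we have
\begin{equation}\label{eq:shift}
\Pr_\theta\bigl[\ell(z+b)\ne\ell(z)\bigr]\le\frac bw=\frac{3kb}{t}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:lp}}

The implications (a)$\Rightarrow$(b) and (c)$\Rightarrow$(d) are immediate, and
(d)$\Rightarrow$(a) follows from Lemma~\ref{lem:In}. We prove
(b)$\Rightarrow$(c). By Section~\ref{sec:pol} we may assume that $\Gamma$ is a
core. We may also take $\eps=\lp(\cI)$.

If $\eps=0$, then $\cI$ is graded, as noted after Lemma~\ref{lem:good}. It has a
solution by Corollary~\ref{cor:graded}, and we find one by Corollary~\ref{cor:bw}
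and Theorem~\ref{thm:bw}. If $\eps>0$, we proceed as follows.
\begin{itemize}
\item Compute an optimal solution of the basic LP.
\item Choose $(t,\theta)$ in the support of $\Xi_\eps$ so as to minimize the
weight of the constraints that are not good.
\item Output an assignment that satisfies all good constraints.
\end{itemize}
The assignment in the last step exists by Lemma~\ref{lem:good} and
Corollary~\ref{cor:graded}, and it can again be found in polynomial time. The
second step also takes polynomial time. The number $\eps$ has polynomial bit
length, so there are polynomially many thresholds. For each of them, the set of
good constraints changes only at those $\theta$ for which $z/w+\theta$ is an
integer, where $z$ is one of the polynomially many arguments of $\ell$
in~\eqref{eq:good}.

It remains to bound the expected loss for $(t,\theta)\sim\Xi_\eps$. For fixed
$t$, inequality~\eqref{eq:shift} and the union bound give
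\[
\Pr_\theta[C\text{ is not good}]\le3k^22^s\cdot\frac{e_C}{t}.
\]
The thresholds form a geometric sequence with ratio $2$. Hence, for every
$p\in\Delta_D$,
\[
\E_t\Bigl[\frac{e(p)}t\Bigr]
=\frac1m\sum_{a\in D}\ \sum_{t>p(a)}\frac{p(a)}t\le\frac{2s}m.
\]
By~\eqref{eq:tmin}, the weighted average of $\eps_C/t$ is at most $s\sqrt\eps$.
So the expected weight of the constraints that are not good is at most
\[
3k^22^s\Bigl(s\sqrt\eps+\frac{2ks}m\Bigr)=O\Bigl(\frac1{\log(1/\eps)}\Bigr).
\]
The algorithm does at least as well as this expectation. \qed

\section{Spacious Schemes and Variable Deletion}\label{sec:spacious}

We now prove the algorithmic half of Theorem~\ref{thm:del-informal}.

\begin{theorem}\label{thm:del}
If $\Gamma$ has symmetric polymorphisms of all arities, then $\CSP(\Gamma)$ is
deletion-robust with loss $O(\log\log(1/\eps)/\log(1/\eps))$ as $\eps\to0$. The
algorithm is deterministic.
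\end{theorem}

A variable may occur in arbitrarily many constraints, so we cannot afford to
delete it whenever one of them fails to be good. The decision to delete has to
depend on the distribution of that variable alone.

\subsection{Spacious Partial Schemes}

Call a tuple $(p_1,\dots,p_r)\in\Delta_D^r$ \emph{$\delta$-feasible} for $R$ if
some distribution $\mu$ on $D^r$ with these marginals has $\mu(R)\ge1-\delta$.
For example, if each entry of a $0$-feasible tuple is moved by at most $\delta/k$
in total variation distance, the result is $\delta$-feasible. The next definition
is an errorless counterpart, for the LP, of the spaciously robust schemes
of~\cite{BCGPZ26}.

\begin{definition}[Spacious partial scheme]
Let $\Xi$ be a probability distribution. A family of maps
$\rho_\xi:\Delta_D\to D\cup\{\bot\}$, indexed by the outcomes $\xi$ of $\Xi$, is
a \emph{$(\delta,\beta)$-spacious partial scheme} for $\Gamma$ if:
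\begin{enumerate}
\item[(S1)] for every $p\in\Delta_D$, we have
$\Pr_{\xi\sim\Xi}[\rho_\xi(p)=\bot]\le\beta$;
\item[(S2)] for every $\xi$, every $R\in\Gamma$ and every tuple $(p_1,\dots,p_r)$
that is $\delta$-feasible for $R$, we have
$(\rho_\xi(p_1),\dots,\rho_\xi(p_r))\in R^\bot$.
\end{enumerate}
\end{definition}

For $\xi=(t,\theta)$ in the support of $\Xi_\delta$, call $p\in\Delta_D$
\emph{safe} if
\begin{equation}\label{eq:safe}
e(p)\le\frac tm\qquad\text{and}\qquad
\ell\Bigl(p(T)+\frac{(k+1)t}m\Bigr)=\ell\bigl(p(T)\bigr)
\quad\text{for all }T\subseteq D.
\end{equation}

\begin{lemma}\label{lem:scheme}
Let $\Gamma$ be a core with a symmetric polymorphism of arity $N$. For all
sufficiently small $\delta>0$, there is a $(\delta,\beta)$-spacious partial
scheme over $\Xi_\delta$ with $\beta=O(\log\log(1/\delta)/\log(1/\delta))$, in
which $\rho_\xi(p)\ne\bot$ exactly when $p$ is safe.
\end{lemma}
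\begin{proof}
Take $\delta$ small enough that $sm\sqrt\delta\le1$. By~\eqref{eq:tmin}, every
threshold then satisfies $\delta\le t/m$.

Fix $\xi$. Consider the infinite instance whose variables are the safe points,
and which imposes $R$ on every tuple of safe points that is $\delta$-feasible for
$R$. Every finite part of it has an LP solution in which each point is its own
distribution and $\eps_C\le\delta$ for all $C$. By the first condition
in~\eqref{eq:safe},
\[
e_C\le\delta+\frac{kt}m\le\frac{(k+1)t}m.
\]
By the second condition and the monotonicity of $\ell$, every constraint is good.
So every finite part has a solution, by Lemma~\ref{lem:good} and
Corollary~\ref{cor:graded}. Since $D$ is finite, compactness gives a solution of
the whole instance. Let $\rho_\xi$ be this solution on safe points, and $\bot$
elsewhere. Then (S2) holds.

For (S1), fix $p$. If $e(p)>t/m$, then some $a\in D$ satisfies
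$p(a)<t<sm\cdot p(a)$. For each $a$, at most $\log_2(sm)+1$ of the $m$ thresholds
lie in this interval. Using~\eqref{eq:shift} for the second condition
in~\eqref{eq:safe}, we obtain
\[
\Pr_\xi[p\text{ is not safe}]
\le\frac{s(\log_2(sm)+1)}m+\frac{3k(k+1)2^s}m
=O\Bigl(\frac{\log m}m\Bigr).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:del}}

We may assume that $\Gamma$ is a core. We use the following \emph{deletion LP}.
Each variable $x$ has a distribution $q_x$ on $D\cup\{\bot\}$. Each constraint
$C$ has a distribution $\nu_C$ on $R^\bot$ whose $i$-th marginal is $q_{x_i}$.
The objective is to minimize the weighted average of the numbers $q_x(\bot)$.
Every partial solution gives an LP solution of the same cost. So it is enough to
prove the bound when $\eps$ is the optimum of this LP.

If $\eps=0$, then $\lp(\cI)=0$, and we find a solution as in the proof of
Theorem~\ref{thm:lp}. If $\eps$ exceeds a small constant depending on $\Gamma$,
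we delete every variable. Otherwise let $\delta=k\sqrt\eps$ and do the following.
\begin{itemize}
\item Delete every variable with $q_x(\bot)>\sqrt\eps$.
\item Fix $a_0\in D$. Let $p_x$ and $\mu_C$ be the images of $q_x$ and $\nu_C$
under the substitution $\bot\mapsto a_0$.
\item Choose $\xi$ in the support of $\Xi_\delta$ so as to minimize the weight of
the variables $x$ for which $p_x$ is not safe. Delete these variables.
\item Output a solution of the instance induced on the remaining variables.
\end{itemize}

The first step deletes weight at most $\sqrt\eps$, by Markov's inequality. If a
constraint survives that step, then a tuple drawn from $\nu_C$ contains $\bot$
with probability at most $k\sqrt\eps$, and otherwise lies in $R$. So
$\mu_C(R)\ge1-\delta$, and $(p_{x_1},\dots,p_{x_r})$ is $\delta$-feasible. By
(S1), the third step deletes weight at most $\beta$. By (S2), the map
$x\mapsto\rho_\xi(p_x)$ is a solution of the remaining instance. The total cost
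is at most
\[
\sqrt\eps+\beta=O\Bigl(\frac{\log\log(1/\eps)}{\log(1/\eps)}\Bigr).
\]

The algorithm never has to evaluate $\rho_\xi$. Safety is the explicit
condition~\eqref{eq:safe}, so the best $\xi$ can be found by enumeration as in
Section~\ref{sec:lp}. The last step takes polynomial time by
Corollary~\ref{cor:bw} and Theorem~\ref{thm:bw}. \qed

\begin{remark}\label{rem:lower}
Assuming the UGC and $\mathrm{P}\ne\mathrm{NP}$, the loss in
Theorem~\ref{thm:del} cannot be improved to $o(1/\log(1/\eps))$. Let $\Gamma$ be
Horn-3-SAT together with equality, and take a Horn-3-SAT instance with weighted
constraints. In each constraint $C$, replace the first argument by a new variable
$x_C$, constrained to equal the old one. Give $x_C$ the weight of $C$. Give each
old variable the total weight of the constraints that contained it. The weights
sum to a number between $2$ and $4$, and we normalize them. If an assignment
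violates weight $\eps$, then deleting the corresponding variables $x_C$ gives a
partial solution of cost at most $\eps$. Conversely, any completion of a partial
solution of cost $c$ violates weight at most $4c$ in the original instance. So
the lower bound of Guruswami and Zhou~\cite{GZ12} carries over.
\end{remark}

\section{Hardness of Variable Deletion}\label{sec:hard}

The following theorem completes the proof of Theorem~\ref{thm:del-informal}.

\begin{theorem}\label{thm:hard}
Assume the UGC. Suppose that $\Gamma$ has no symmetric polymorphism of some arity
$n$. Then there is $\gamma>0$ such that, for every $\eps>0$, it is NP-hard to
distinguish instances that have a partial solution of cost at most $\eps$ from
instances that have no partial solution of cost at most $\gamma$.
\end{theorem}

\subsection{A Strong Form of Unique Games}

We need a form of the UGC due to Khot and Regev~\cite{KR08}. We include a short
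proof of the version that we use.

\begin{lemma}\label{lem:strong}
Assume the UGC. For every $\eta\in(0,1)$ there is an $L$ for which it is NP-hard
to distinguish the following two kinds of unique games with label set $[L]$.
\begin{itemize}
\item \textsc{Yes}: for some labeling, a random left vertex has \emph{all} its
edges satisfied with probability at least $1-\eta$.
\item \textsc{No}: the value is at most $\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $b=\lceil2/\eta^2\rceil$ and $\zeta=\eta/b$. Start from a game whose value is
at least $1-\zeta$ or at most $\zeta$. To sample an edge of the new game, choose
a random left vertex $u$, then $b$ independent random edges at $u$, and then one
of these $b$ edges, say $(u,v,\pi)$. The new edge joins the $b$-tuple, as a left
vertex, to $v$, with the permutation $\pi$.

If the old value is at least $1-\zeta$, give each tuple the label of its vertex
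$u$. All $b$ edges are then satisfied with probability at least
$1-b\zeta=1-\eta$.

If the old value is at most $\zeta$, fix a labeling $\Lambda$ of the new game.
Say that $(u,v,\pi)$ \emph{suggests} the label $\pi(\Lambda(v))$. Two independent
edges at a random $u$ suggest the same label with probability at most $\zeta$,
since labeling $u$ by a random suggestion is a randomized labeling of the old
game. Let $\phi$ be the fraction of satisfied edges at a random tuple. All
satisfied edges at a tuple make the same suggestion. So
$\E[\phi^2]\le1/b+\zeta\le\eta^2$, and hence $\E[\phi]\le\eta$.
\end{proof}

\subsection{The Reduction}

By Lemma~\ref{lem:In}, the instance $\cI_n$ has no solution. Let $X$ be its set
of variables, and put $\gamma=1/(4|X|)$. Fix an ordering $\bar x:[n]\to D$ of
each multiset $x\in X$. By the definition of $\cI_n$, for each of its constraints
$((x_1,\dots,x_r),R)$ there are permutations $\sigma_1,\dots,\sigma_r$ of $[n]$
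such that
\begin{equation}\label{eq:rows}
\bigl(\bar x_1(\sigma_1(j)),\dots,\bar x_r(\sigma_r(j))\bigr)\in R
\qquad\text{for all }j\in[n].
\end{equation}

Fix an integer $B\ge2/\eps$ and let $\Omega=[n]\times[B]$. A symbol
$(j,b)\in\Omega$ has \emph{index} $j$, and it is \emph{wild} if $b=1$. For
$x\in X$, let $\val_x(j,b)$ be $\bot$ if the symbol is wild, and $\bar x(j)$
otherwise.

Take a game from Lemma~\ref{lem:strong}, with $\eta\le\eps/2$ to be chosen later.
We build the following instance of $\CSP(\Gamma)$.
\begin{itemize}
\item The variables are the triples $(u,x,y)$, where $u$ is a left vertex,
$x\in X$, and $y\in\Omega^L$ is viewed as a map $[L]\to\Omega$. The weights are
given by choosing $u$ from the game, and $x$ and $y$ uniformly, all
independently.
\item Take a right vertex $v$, a constraint $((x_1,\dots,x_r),R)$ of $\cI_n$, and
for each $i\in[r]$ an edge $(u_i,v,\pi_i)$ and a string $y_i\in\Omega^L$. If
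\begin{equation}\label{eq:test}
\bigl(\val_{x_1}(y_1(l)),\dots,\val_{x_r}(y_r(l))\bigr)\in R^\bot
\qquad\text{for all }l\in[L],
\end{equation}
then impose $R$ on the variables $(u_i,x_i,y_i\circ\pi_i^{-1})$, $i\in[r]$.
\end{itemize}
All parameters are constants, so this takes polynomial time.

\paragraph{Completeness.}
Let $\Lambda$ be a labeling as in the \textsc{Yes} case. Put
$f(u,x,y)=\val_x(y(\Lambda(u)))$ if all edges at $u$ are satisfied, and
$f(u,x,y)=\bot$ otherwise. The deleted weight is at most $\eta+1/B\le\eps$.
Consider a constraint with no deleted variable. Then
$\pi_i^{-1}(\Lambda(u_i))=\Lambda(v)$ for all $i$, so its values form the tuple
in~\eqref{eq:test} for $l=\Lambda(v)$. That tuple contains no $\bot$, so it lies
in $R$. Thus $f$ is a partial solution.

\subsection{Soundness Analysis}

Define a Markov operator $T$ on $\Omega$ as follows. With probability $1/2$,
resample the second entry of the symbol. With probability $1/2$, resample the
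index if the symbol is wild, and do nothing otherwise. This operator is symmetric
and irreducible, and its diagonal is positive. It changes the index only of wild
symbols. Let $\tau$ and $d$ be given by Theorem~\ref{thm:dmr} for this $T$ and
$\kappa=1/(2sk)$. They do not depend on $\eta$ or $L$.

Suppose that $f$ is a partial solution of cost at most $\gamma$. For $a\in D$,
let $f_{u,x,a}:\Omega^L\to\{0,1\}$ be the indicator of $f(u,x,y)=a$. For a right
vertex $v$, put
\[
F_{v,x,a}(y)=\E\bigl[f_{u,x,a}(y\circ\pi^{-1})\bigr],
\]
where the expectation is over a random edge $(u,v,\pi)$ at $v$. The bound on the
cost says that
\[
\E_v\sum_{x\in X}\Bigl(1-\sum_{a\in D}\E_y F_{v,x,a}(y)\Bigr)
\le|X|\gamma=\frac14.
\]
Call $v$ \emph{typical} if the sum over $x$ is at most $1/2$. A random $v$ is
typical with probability at least $1/2$.

\begin{claim}\label{claim:inf}
If $v$ is typical, then $\Inf^{\le d}_l(F_{v,x,a})\ge\tau$ for some $x$, $a$ and
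$l$.
\end{claim}
\begin{proof}
Assume otherwise. Since $v$ is typical, for each $x\in X$ we can choose
$a_x\in D$ such that $F_x:=F_{v,x,a_x}$ has mean at least $1/(2s)$. We show that
$x\mapsto a_x$ is a solution of $\cI_n$, which is a contradiction.

Say that $y\in\Omega^L$ \emph{fits} $z\in[n]^L$ if, for every $l$, the symbol
$y(l)$ is wild or has index $z(l)$. Let $Z_x$ be the set of $z$ that are fitted
by no $y$ with $F_x(y)>0$. Let $H_x$ be the indicator of those $y'\in\Omega^L$
whose string of indices lies in $Z_x$. If $T^{\otimes L}$ can move $y$ to $y'$,
then $y$ fits the string of indices of $y'$. Hence
$\langle F_x,T^{\otimes L}H_x\rangle=0$. By Theorem~\ref{thm:dmr}, the mean of
$H_x$, which is the density of $Z_x$, is less than $\kappa$.

Now take a constraint $((x_1,\dots,x_r),R)$ of $\cI_n$, with permutations as
in~\eqref{eq:rows}. If $z\in[n]^L$ is uniform, then so is each $\sigma_i\circ z$.
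Since $r\kappa<1$, some $z$ satisfies $\sigma_i\circ z\notin Z_{x_i}$ for all
$i$. So for each $i$ there is a string $y_i$ that fits $\sigma_i\circ z$ and has
$F_{x_i}(y_i)>0$. The latter means that some edge $(u_i,v,\pi_i)$ satisfies
\[
f(u_i,x_i,y_i\circ\pi_i^{-1})=a_{x_i}.
\]
For each $l$, either some $y_i(l)$ is wild, or the tuple in~\eqref{eq:test} is
the tuple in~\eqref{eq:rows} for $j=z(l)$. So~\eqref{eq:test} holds, and our
instance imposes $R$ on these $r$ variables. None of them is deleted. Therefore
$(a_{x_1},\dots,a_{x_r})\in R$.
\end{proof}

We finish by decoding a labeling. Give each typical $v$ a label $l$ as in
Claim~\ref{claim:inf}, with its witnesses $x$ and $a$. By convexity, a random
edge $(u,v,\pi)$ at $v$ satisfies
$\E\bigl[\Inf^{\le d}_{\pi(l)}(f_{u,x,a})\bigr]\ge\tau$. So with probability at
least $\tau/2$, the label $\pi(l)$ belongs to
\[
J_u=\bigl\{l':\Inf^{\le d}_{l'}(f_{u,x',a'})\ge\tau/2
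\text{ for some }x'\in X,\ a'\in D\bigr\}.
\]
This set has at most $2|X|sd/\tau$ elements. Give each $u$ a uniformly random
label from $J_u$ if it is nonempty, and label all remaining vertices arbitrarily.
A random edge is then satisfied with probability at least
\[
\frac12\cdot\frac\tau2\cdot\frac{\tau}{2|X|sd}=\frac{\tau^2}{8|X|sd}.
\]
Choose $\eta$ below this number. Then a \textsc{No} game yields an instance with
no partial solution of cost at most $\gamma$. This proves
Theorem~\ref{thm:hard}. \qed

\section{Conclusion}\label{sec:concl}

For finite languages, we have shown that one decidable condition characterizes
exact solvability by the basic LP, robust solvability by the basic LP, and, given
the UGC and $\mathrm{P}\ne\mathrm{NP}$, robustness under variable deletion.
Several questions remain.

\begin{itemize}
\item Can the factor $\log\log(1/\eps)$ in Theorem~\ref{thm:del} be removed? It
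arises because a safe point must keep a margin against the discarded mass of
every other safe point.

\item Can the arity in Theorem~\ref{thm:arity-informal} be made independent of
$k$, as the results of Brady and Mui~\cite{BM21} suggest? Our cover gives
separate tags to all components of $H_C$, and their number grows with $k$.

\item Which promise CSPs are deletion-robust? Our algorithm applies a symmetric
polymorphism to a solution of the cover. This composes polymorphisms, which is
not possible in the promise setting.
\end{itemize}

\end{document}
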